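\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\P{\mathbb P}\def\A{\mathbb A}\def\kk{\Bbbk}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cI{\mathcal I}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cS{\mathcal S}\def\cV{\mathcal V}\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\fM{\mathfrak M}\def\fm{\mathfrak m}\def\Mb{\overline M_{g,N}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\la{\lambda}\def\om{\omega}
\def\si{\sigma}\def\vph{\varphi}\def\La{\Lambda}\def\Th{\Theta}
\def\lra{\longrightarrow}
\def\GW{\mathrm{GW}}\def\NS{\mathrm{NS}}\def\Fil{\mathrm{Fil}}\def\dR{\mathrm{dR}}
\def\tr{\mathrm{tr}}\def\Spec{\operatorname{Spec}}\def\Spin{\mathrm{Spin}}

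\begin{document}

\title{On the Multiple Cover Formula\\ for Holomorphic Symplectic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove Oberdieck's multiple cover conjecture for the reduced Gromov-Witten invariants of varieties of $K3^{[n]}$ type, in all genera and with any number of marked points. The formula holds in the cohomology of the moduli space of curves, and the proof also gives the cycle-valued conjectures of Oberdieck and Pandharipande for $K3$ and abelian surfaces. Away from finitely many primes, we establish a multiple cover formula for every irreducible holomorphic symplectic variety with $b_2\ge7$. The multiple cover terms arise from stable maps in characteristic~$p$ that factor through Frobenius.
\end{abstract}

\tableofcontents

\section{Introduction}

The symplectic sum formula computes only sums of Gromov-Witten (GW) invariants, taken over degrees that differ by vanishing cycles. Ionel and Parker~\cite{IP} proposed a way to separate these degrees. Tehrani and Zinger~\cite{TZ} showed that it gives qualitative information, but rarely numbers. The basic examples in~\cite{TZ} are the $K3$ surface and the four-torus, whose curves are counted by reduced GW-invariants. For these two manifolds, the effect of a vanishing cycle is governed by the dependence of the invariants on the divisibility of the degree. We determine this dependence, both for the two surfaces and for their higher-dimensional analogues.

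\subsection{Vanishing cycles and divisibility}

The $K3$ surface is the sum of two rational elliptic surfaces along a fiber. The vanishing cycles form a primitive isotropic lattice $\mathcal R\approx\Z^2$, orthogonal to the fiber class $\mathfrak f$ and to a section class $\mathfrak s$. The degrees
\begin{equation}\label{coset}
m(\mathfrak s+h\mathfrak f)+\tau,\qquad \tau\in\mathcal R,
\end{equation}
all have the same square, while their divisibilities run through all divisors of~$m$. The primitive ones are understood through~\cite{BL,MPT}. No deformation or diffeomorphism relates them to the others.

Fix $g,N$ with $2g-2+N>0$; the remaining cases reduce to these by the divisor relation. For a smooth projective variety $X$ with a holomorphic symplectic form and a nonzero curve class $\be$, let
$$\GW^X_\be=(\mathrm{st}\times\mathrm{ev})_*\big[\overline M_{g,N}(X,\be)\big]^{\mathrm{red}}\in H^*(\Mb)\otimes H^*(X)^{\otimes N}$$
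be the push-forward of the reduced virtual class of \cite{MP,KL}. Denote by $\Psi_k$ the operator that multiplies $H^i(\Mb)$ by $k^{i/2}$.

\subsection{Multiple cover formulas}

Let $S$ be a complex projective $K3$ or abelian surface and $S^{[n]}$ be its Hilbert scheme of $n\ge1$ points, with the standard symplectic form. The \textsf{degree} of a curve in $S^{[n]}$ is the pair $(b,d)\in\NS(S)\oplus\Z$, where $b$ is the class swept out in $S$ and $d$ is the degree of the tautological bundle $\cO^{[n]}$. For a $K3$ surface, this is the homology class $b+dA$ of~\cite{O2}. We call $b$ \textsf{positive} if it pairs positively with some ample class.

An isomorphism $\vph\colon H^*(S)\to H^*(S')$ of graded algebras over a field of characteristic~0 is \textsf{admissible} if it preserves the point class. It acts on the cohomology of the Hilbert schemes through the Nakajima operators.

\begin{thm}\label{main1}
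Let $S$ be a $K3$ or abelian surface, $n\ge1$, $b\in\NS(S)$ be positive, and $d\in\Z$. For each $k\in\Z^+$ dividing $(b,d)$, let $\vph_k\colon H^*(S)\to H^*(S_k)$ be an admissible isomorphism such that $\vph_k(b/k)$ is a primitive positive element of $\NS(S_k)$. Then
\begin{equation}\label{main1e}
\GW^{S^{[n]}}_{(b,d)}=\sum_{k|(b,d)}(-1)^{d-d/k}\,\Psi_k\,\vph_k^{-1}\,\GW^{S_k^{[n]}}_{(\vph_k(b/k),\,d/k)}\,.
\end{equation}
\end{thm}

In particular, the invariants in each individual degree~\eqref{coset}, with arbitrary insertions, are determined by the primitive ones.

For $K3$ surfaces $S$, the pairing of~\eqref{main1e} with tautological classes is the conjecture stated in \cite[Section~1.4]{O2}. By \cite[Lemma~3]{O1}, it is equivalent to Oberdieck's multiple cover conjecture~\cite{O1} for all varieties of $K3^{[n]}$ type. It was proved in~\cite{O2} for $g=0$ and $N\le3$. The $n=1$ case of~\eqref{main1e} is the cycle-valued conjecture of~\cite{OP2}, which strengthens \cite[Conjecture~C2]{OP1}. Its numerical version was known
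\begin{itemize}
\item for $K3$ surfaces in genus~0 \cite{KMPS}, for $\lambda_g$-integrals \cite{PT}, and in divisibility~2 \cite{BB};
\item for a class of integrands on abelian surfaces that includes all stationary descendants \cite{BC};
\item for point insertions and one Hodge class on both surfaces \cite{OP2}.
\end{itemize}
In~\cite{OP2}, the full numerical version for surfaces is derived from a conjectural GW/PT correspondence. We use none of these results.

Oberdieck~\cite{O1} expected a similar formula for all irreducible holomorphic symplectic varieties~$X$, but left its form open. Let $\La=H^2(X;\Z)$, with the Beauville-Bogomolov form~$q$. We view curve classes modulo torsion as elements of $\La^\vee\subset\La_\Q$. For any nonzero $\be\in\La^\vee$, the class $\GW_\be$ is defined by deforming $X$ so that $\be$ becomes a Hodge class which is positive on an ample divisor. The group $G=\Spin(\La_\Q)$ acts on the ring $H^*(X;\Q)$; see~\cite{Ve}. Congruences in $G(\Q)$ are taken in the Clifford algebra of~$\La$.

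\begin{thm}\label{main2}
Let $X$ be an irreducible holomorphic symplectic variety with $b_2(X)\ge7$ and $\be\in\La^\vee$ be primitive. There exists $D\in\Z^+$ with the following properties.
\begin{enumerate}
\item For every $u\in\Z^+$ prime to $D$, there exists $\vph_u\in G(\Q)$ such that $\vph_u\equiv1$ modulo $D$ and $\vph_u(u\be)$ is a primitive element of $\La^\vee$.
\item For any such $\vph_u$, all $m\in\Z^+$ prime to $D$, all $g,N$, and all tautological $\al\in H^{2a}(\Mb)$,
$$\int_{\Mb}\al\cdot\GW_{m\be}=\sum_{k|m}k^{3g-3+N-a}\,\vph_{m/k}^{-1}\int_{\Mb}\al\cdot\GW_{\vph_{m/k}(m\be/k)}\ \in H^*(X)^{\otimes N}.$$
\end{enumerate}
\end{thm}

All known deformation types have $b_2\ge7$, but the proof does not depend on a classification. For the types not covered by Theorem~\ref{main1}, we obtain no statement at the primes dividing~$D$.

\subsection{The role of Frobenius}

A divisible class and a primitive class can have the same specialization to characteristic~$p$. Let $L$ be a primitive line bundle on a $K3$ surface over $\overline\F_p$. The locus of lifts of this surface to which $L^p$ extends has a component on which $L$ extends and a component on which $L^p$ becomes primitive. The reduced invariants of the two components would agree if the reduced class existed in characteristic~$p$. It does not, because the cosection defining it vanishes on the maps $f$ with $df=0$. These are the maps that factor through the Frobenius morphism of the domain. We show that their contribution is, up to sign, the pullback of the GW-class of degree $L$ by the Frobenius morphism of $\Mb$. This pullback is the operator~$\Psi_p$. For covers of an elliptic fiber, the resulting identity takes the form of the Eichler-Shimura relation.

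The relation between $L$ and $L^p$ in deformations goes back to Artin~\cite{Ar}. Frobenius was used in~\cite{KSV}, on the mirror side, to study the integrality of instanton numbers. Our computation uses cosection localization~\cite{KL} in the Koszul form of~\cite{PV}, and Hochster's theta invariant~\cite{Ho}. The evaluation of a localized class through a Lagrangian subbundle follows the pattern of~\cite{CL,OT}. This subbundle comes from Mumford's treatment of theta characteristics~\cite{Mu}, applied to Raynaud's self-dual sheaf of exact forms~\cite{Ra}.

\subsection{Outline of the paper}

Section~\ref{prelim} sets up the tools. Section~\ref{frob} proves the main identity, Theorem~\ref{engine}, for families in mixed characteristic that carry suitable \textsf{period functions}. These functions are constructed in Section~\ref{period}. Theorems~\ref{main1} and~\ref{main2} are deduced in Sections~\ref{hilb} and~\ref{hk}, respectively.

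\section{Review of preliminaries}\label{prelim}

Throughout, $p$ is a prime, $\kk=\overline\F_p$, and $W$ is the ring of Witt vectors of $\kk$. Let $R=W[[t]]$, $\fm\subset R$ be the maximal ideal, and $B=\Spec R$. The subscript $\kk$ denotes a closed fiber. We fix a prime $\ell\ne p$ and identify an algebraic closure of $W[1/p]$ with $\C$. Chow groups $A_*$ and Grothendieck groups $G_0$ of coherent sheaves have rational coefficients.

\subsection{Stable maps in mixed characteristic}

Let $\cX\to B$ be smooth and projective, with relative tangent bundle $T_\cX$ and a nondegenerate relative 2-form~$\om$. Let $\fM$ be the stack of prestable $N$-marked genus~$g$ curves. By a \textsf{moduli space}, we mean a finite union $\cM$ of connected components of the stack of nonconstant stable maps to the fibers of~$\cX$.

By~\cite{AO}, $\cM$ is proper over $B$ and has finite diagonal. It need not be Deligne-Mumford, but it is a quotient stack, and we use the Chow groups of~\cite{EG}. By \cite[Theorem~2.7]{EHKV}, there is a finite surjection $\widetilde M\to\cM$ from a scheme. Over each point of $B$, the group $A_*(\cM)$ is the coequalizer of $A_*(\widetilde M\times_\cM\widetilde M)\rightrightarrows A_*(\widetilde M)$; see~\cite{Ki}. Thus the push-forward by $\mathrm{st}\times\mathrm{ev}$ is defined and commutes with specialization.

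For a family $f\colon C\to\cX$ of stable maps over a base $T$, we view $df$ as a section of $f^*T_\cX\otimes\om_{C/T}$. It defines the \textsf{cosection}
$$\si\colon R^1\pi_*f^*T_\cX\lra\cO_T,\qquad\si(\xi)=\int_C\om(\xi,df).$$
By duality, the zero scheme of $\si$ is the locus $df=0$. In characteristic~0, $\si$ is therefore surjective. The reduced class is the intersection of the normal cone with the zero section of $\ker\si$.

Let $\overline T$ be an Artinian local $B$-scheme with residue field $\kk$ and $T\subset\overline T$ be defined by an ideal $J$ with $J^2=0$. Given $f\in\cM(T)$ and an extension of its domain over $\overline T$, let $o(f)\in H^1(C;f^*T_\cX\otimes J)$ be the obstruction to extending~$f$. We call $w\in R$ a \textsf{period function} for $\cM$ if, in every such situation,
\begin{equation}\label{per}
w\in J\qquad\hbox{and}\qquad\si\big(o(f)\big)=w .
\end{equation}

\begin{lmm}\label{model}
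Let $w$ be a period function for $\cM$ and $i\in\Z$. There exist a smooth morphism $M\to\cM$, a closed embedding of $M$ over $\fM_B$ into an affine scheme $U$ smooth over $\fM_B$, a vector bundle $E$ on $U$, and sections $s$ of $E$ and $\si$ of $E^\vee$, such that
\begin{enumerate}
\item the pullback $A_i(\cM_\kk)\to A_*(M_\kk)$ is injective;
\item $E|_M$ is the virtual normal bundle of $M$ in $U$, and $s$ generates the ideal $I$ of $M$ and induces the canonical map $E^\vee|_M\to I/I^2$;
\item $\si|_M$ is the composition of $E|_M\twoheadrightarrow R^1\pi_*f^*T_\cX$ with the cosection, and $\si(s)=w$.
\end{enumerate}
\end{lmm}

\begin{proof}
Write $\cM=[P/\mathrm{GL}]$, where $P$ parametrizes stable maps with a basis of sections of a sufficiently ample natural line bundle on the domain. Forgetting the map gives an equivariant morphism $P\to P'$, with $P'$ quasi-projective and $[P'/\mathrm{GL}]$ smooth over $\fM_B$. Let $V$ be the space of matrices of maximal rank with a large number of columns. The schemes $(P\times V)/\mathrm{GL}$ and $(P'\times V)/\mathrm{GL}$ are quasi-projective, and the first satisfies~(1). By Jouanolou's trick, we can replace both by affine bundles over them whose total spaces $M$ and $U'$ are affine. The morphism between them lifts, since $M$ is affine. Embed $M$ into $U=U'\times\A^e$.

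The stack $\cM$ is the truncation of a derived mapping stack, with tangent complex $R\pi_*f^*T_\cX$ over $\fM_B$. Since $M$ is affine, it extends to a derived scheme $\mathbf M$ smooth over this stack, and $M\to U$ extends to~$\mathbf M$. The virtual normal bundle is the normal bundle of the quasi-smooth embedding $\mathbf M\to U$. It extends to a bundle $E$ after $U$ is replaced by an affine \'etale neighborhood of~$M$. Lift the canonical map and the cosection to $s$ and $\si$, and shrink $U$ so that $s$ generates~$I$.

The image of $s$ in $R^1\pi_*f^*T_\cX\otimes I/I^2$ is the universal obstruction. So the condition $\si(s)-w\in I^2$ is intrinsic to $\cM$, and it is open. It holds along $\cM_\kk$ by~\eqref{per}, and thus everywhere by properness. Adding $A(s)$ to $\si$, for a suitable $A\colon E\to E^\vee$, we obtain $\si(s)=w$.
\end{proof}

\subsection{Koszul factorizations}\label{kos}

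Let $s$ and $\si$ be sections of vector bundles $E$ and $E^\vee$ on a Noetherian scheme $Y$. Denote by $\{s,\si\}$ the $\Z_2$-graded bundle $\bigwedge^*E^\vee$ with the odd operator $\iota_s+\si\wedge$. The square of this operator is $\si(s)$. If $\si(s)=0$, then $\{s,\si\}$ is a complex which is locally contractible outside of the common zero locus $Z$ of $s$ and~$\si$. It defines a homomorphism
$$\chi_{s,\si}\colon G_0(Y)\lra G_0(Z),\qquad[\cG]\lra\big[H^{\rm even}(\{s,\si\}\otimes\cG)\big]-\big[H^{\rm odd}(\{s,\si\}\otimes\cG)\big].$$
This class is constant in any family over $\A^1$ in which $\cG$ is flat and the common zero locus is $Z\times\A^1$. Indeed, by the long exact sequence, its value at a point of $\A^1$ is the Gysin restriction of a fixed element of $G_0(Z\times\A^1)=G_0(Z)$.

A subbundle of a quadratic or symplectic bundle is \textsf{Lagrangian} if it has half the rank and the form vanishes on it. We give $E\oplus E^\vee$ the quadratic form $(\xi,\xi^*)\to\xi^*(\xi)$.

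\begin{lmm}\label{spinor}
Let $Y$ be affine and $\Th\subset E\oplus E^\vee$ be Lagrangian. The parity of the fiberwise dimension of $\Th\cap E^\vee$ is locally constant. If $(s,\si)$ is a section $s'$ of $\Th$, then $\{s,\si\}$ is isomorphic to the Koszul complex $\{s',0\}$, tensored with a line bundle and shifted by this parity.
\end{lmm}

\begin{proof}
Choose a Lagrangian complement of $\Th$. The Clifford algebra of $E\oplus E^\vee$ is then the full endomorphism algebra of both $\bigwedge^*E^\vee$ and $\bigwedge^*\Th^\vee$. So these graded modules differ by a graded line bundle, namely the annihilator of $\Th$ in $\bigwedge^*E^\vee$. At each point, this line is spanned by the product of $\det(\Th\cap E^\vee)$ with an even element.
\end{proof}

For a quasi-projective scheme over a field, the graded pieces of the dimension filtration on $G_0$ are the Chow groups \cite[Chapter~18]{Fu}. We call the image of a class in a graded piece its \textsf{leading term}. Leading terms commute with specialization and with Gysin maps of zero sections. In particular, the leading term of a Koszul complex is the localized Euler class.

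\subsection{Formal Brauer groups}\label{brauer}

Let $P$ be a power series ring over $W$ and $V$ be smooth and projective over $P$, with free Hodge cohomology. Assume that $H^3(\cO_V)=0$, and that either $H^1(\cO_V)=0$ or $V$ is an abelian scheme. By~\cite{AM,St}, the functor
$$\Phi_V(\cN)=H^2(V;1+\cO_V\otimes_P\cN)$$
on nilpotent $P$-algebras is a smooth formal group with tangent space $H^2(\cO_V)$. Its logarithm is induced by the usual one.

The connecting homomorphism of $\cO_V^*\to\cO_{V_\kk}^*$ assigns to each line bundle $L$ on $V_\kk$ a point $w_L$ of $\Phi_V$, with coordinates in the maximal ideal of~$P$. This point is additive in $L$ and depends only on the class of $L$ in $\NS(V_\kk)$. The bundle $L$ extends over an Artinian $T$ if and only if $w_L$ vanishes on~$T$. In this case, the obstruction to extending it over a square-zero extension $\overline T$ is $w_L\in\Phi_V(J)=H^2(\cO_V)\otimes J$.

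If $\Phi_V$ has dimension~1, we choose a coordinate on it and view $w_L$ as an element of $P$. Let $\eta$ be the corresponding generator of $H^2(\cO_V)$. Then
\begin{equation}\label{pser}
w_{L^p}=[p](w_L),\qquad[p](z)=pz+a_2z^2+\cdots.
\end{equation}
Modulo the maximal ideal, $[p](z)$ is a series in $z^p$. Thus $a_2$ is not a unit if $p$ is odd. The same is true for $p=2$ if Frobenius vanishes on $H^2(\cO_{V_\kk})$, since the height is then greater than~1.

\section{Inseparable stable maps}\label{frob}

Section~\ref{normal} describes the maps with $df=0$ and shows that their normal complex is self-dual. The main identity is stated in Section~\ref{stmt} and proved in Section~\ref{pf}.

\subsection{The normal complex}\label{normal}

Let $C\to T$ be a prestable curve over an $\F_p$-scheme and $F_C\colon C\to C'$ be its relative Frobenius morphism. The sequence
\begin{equation}\label{cartier}
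0\lra\cO_{C'}\lra F_{C*}\cO_C\stackrel{d}{\lra}F_{C*}\om_{C/T}\stackrel{\rm Tr}{\lra}\om_{C'/T}\lra0
\end{equation}
is exact, consists of $T$-flat sheaves, and commutes with base change. At a node $xy=c$, this follows from $dx^i=ix^i\,dx/x$ and $dy^i=-iy^i\,dx/x$; the trace retains the monomials with $p|i$. Thus a map $f\colon C\to\cX$ satisfies $df=0$ if and only if $f=h\circ F_C$ for some $h\colon C'\to\cX$, which is then unique.

Let $\cB=F_{C*}\cO_C/\cO_{C'}$. By~\eqref{cartier} and duality for the finite morphism $F_C$, the skew-symmetric pairing ${\rm Tr}(y_1\,dy_2)$ identifies $\cB$ with $R\mathcal Hom(\cB,\om_{C'/T})$.

Let $\cE$ be a symplectic bundle on $C'$. If $p=2$, we assume that its form is the polarization of a given quadratic form, and the word Lagrangian refers to the latter. The sheaf $\cV=\cE\otimes\cB$ has a perfect symmetric pairing with values in $\om_{C'/T}$. This pairing is the polarization of a quadratic form $Q_\cV$. For $p=2$, the form $Q_\cV$ is the tensor product of the quadratic form on $\cE$ and the symmetric form on $\cB$.

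\begin{lmm}\label{mumford}
Let $T$ be affine of finite type over $\kk$, and $e\colon\Th\to E$ be a complex of vector bundles representing $R\pi_*\cV$. There exists $a\colon\Th\to E^\vee$ such that
\begin{enumerate}
\item $a(\xi)(e\xi)=0$ for all $\xi\in\Th$;
\item for every module $J$, the restriction of $a$ to $\ker(e\otimes J)=H^0(\cV\otimes J)$ is the Serre pairing with ${\rm cok}\,e=H^1(\cV)$.
\end{enumerate}
The map $(e,a)$ embeds $\Th$ into $E\oplus E^\vee$ as a Lagrangian subbundle.
\end{lmm}

\begin{proof}
The local solutions $a$, if they exist, form a torsor under a coherent sheaf. So we can work locally on $T$. A solution can be pulled back by a homotopy equivalence, so we can also choose the complex. Let $\Sigma\subset C'$ be a sufficiently ample relative divisor disjoint from the nodes, and take
$$\Th=\pi_*\cV(\Sigma),\qquad E=\pi_*\big(\cV(\Sigma)/\cV\big).$$
The residue of $Q_\cV$ along $\Sigma$ is a nondegenerate quadratic form on $\pi_*(\cV(\Sigma)/\cV(-\Sigma))$. The subbundle $\pi_*(\cV/\cV(-\Sigma))=E^\vee$ is Lagrangian, and a Lagrangian complement identifies the whole bundle with $E\oplus E^\vee$. The natural map from $\Th$ to this bundle has the form $(e,a)$. The residue theorem gives~(1), and the description of Serre duality by residues gives~(2).

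By~(2), the map $(e,a)$ is injective on every fiber. Since $\chi(\cV)=0$ by self-duality, $\Th$ and $E$ have the same rank.
\end{proof}

\begin{lmm}\label{parity}
Let $T=\Spec\kk$. If $\mathcal L\subset\cE$ is a Lagrangian subbundle, then
$$h^0(\cE\otimes\cB)\equiv(p-1)\deg\mathcal L\pmod2.$$
If $p$ is odd, such a subbundle exists, and so $h^0(\cE\otimes\cB)$ is even. If $p=2$ and the double cover of $C'$ formed by the two families of Lagrangians is trivial, such a subbundle exists in each family.
\end{lmm}

\begin{proof}
Contracting a parabolic subgroup to its Levi factor deforms $\cE$, with its form, to $\mathcal L\oplus\mathcal L^\vee$. By Lemmas~\ref{spinor} and~\ref{mumford}, this preserves the parity of $h^0$. By duality,
$$h^0(\mathcal L\otimes\cB)+h^0(\mathcal L^\vee\otimes\cB)\equiv\chi(\mathcal L\otimes\cB)=\chi(F_C^*\mathcal L)-\chi(\mathcal L)=(p-1)\deg\mathcal L.$$
In both existence statements, $\cE$ is hyperbolic at the generic points of $C'$; for $p=2$, this follows from Tsen's theorem. Hence its pullback to the normalization is trivial, with its form, on a dense open set containing the preimages of the nodes. Any finite subset of a connected Lagrangian Grassmannian lies in an open affine space. So there is a rational Lagrangian subbundle on the normalization with matching values over the nodes. It extends by properness and descends to~$C'$.
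\end{proof}

\subsection{The Frobenius relation}\label{stmt}

Let $r\ge1$ and suppose that $u_0,\ldots,u_r\in R$ and $w_j=u_0\cdots u_j$ satisfy
\begin{equation}\label{ucond}
u_0=t,\qquad u_j\in p+\fm w_{j-1},\quad u_j\notin pR\qquad\forall~j\ge1.
\end{equation}
Each $R_j=R/(u_j)$ is a discrete valuation ring of characteristic~0, finite over $W$. Let $B_j=\Spec R_j$, with generic point $x_j$. The curves $B_j\subset B$ are distinct, because $u_j=p$ on $B_i$ for $i<j$. For $j<r$, let $\mu_j>0$ be the length of $R/(u_j,u_r)$.

Let $\cM$ and $\cM'$ be moduli spaces such that, over $\kk$, a map $h\circ F_C$ lies in $\cM$ if and only if $h$ lies in~$\cM'$. Denote by
$$\GW_j,\GW_j'\in H^*\big((\Mb)_\kk\times\cX_\kk^N;\Q_\ell\big)$$
the specializations of the reduced GW-classes of the fibers of $\cM$ and $\cM'$ over $x_j$. We write $F$ for the morphism $C\to C'$ of $\fM$ or $\Mb$ in characteristic~$p$.

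\begin{thm}\label{engine}
Suppose $w_r$ is a period function for $\cM$ and $w_{r-1}$ is a period function for $\cM'$. If $p$ is odd, let $\epsilon=1$. If $p=2$, suppose that $\om|_{\cX_\kk}$ is the polarization of a quadratic form and that $(-1)^{h^0(h^*T_\cX\otimes\cB)}$ has the same value $\epsilon$ for all $h\in\cM'(\kk)$. Then
\begin{equation}\label{enginee}
\sum_{j=0}^{r-1}\mu_j\big(\GW_j-\GW_r-\epsilon\,(F\times{\rm id})^*\GW_j'\big)=0.
\end{equation}
\end{thm}

\subsection{Proof of Theorem~\ref{engine}}\label{pf}

Write $w=w_r$, $w'=w_{r-1}$, and $u=u_r$, so that $w=uw'$. Let $\nu_j\in A_*(\cM_\kk)$ and $\nu_j'\in A_*(\cM'_\kk)$ be the specializations of the reduced classes over $x_j$. Choose $M,U,E,s,\si$ as in Lemma~\ref{model}, with $i$ the reduced virtual dimension. On a scheme or stack, the subscript $r$ denotes the restriction to~$B_r$. Since $\si(s)=0$ on $U_r$, and $s$ and $\si$ have no common zeros in characteristic~0, we obtain a class
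$$\chi=\chi_{s,\si}(\cO_{U_r})\in G_0(M_\kk).$$
We compute it in two ways.

\emph{Step 1: the branches.}
Let $\kappa\in G_0(M)$ be the alternating sum of the Koszul homology sheaves $H_i$ of $s$ on $U$. Let $\kappa_j\in G_0(M_\kk)$ be the specialization of its restriction to the fiber over $x_j$. Near this fiber, $\si$ is surjective, so $E=\ker\si\oplus\cO$ and $s=(s_1,w)$. Since $w$ is a uniformizer of $B$ at $x_j$, the restriction of $\kappa$ is the Koszul class of the section $s_1$ of $\ker\si$ on $U_{x_j}$. Thus the leading term of $\kappa_j$ is the pullback of~$\nu_j$.

The complex $\{s,\si\}\otimes\{u,-w'\}$ on $U$ surjects onto $\{s,\si\}|_{U_r}$ with contractible kernel. Filter it so that the first differential is $\iota_s$. The next differential of the spectral sequence is given by $u$ and $-w'$ acting on the sheaves $H_i$. Hence $\chi=\theta(\kappa)$, where
$$\theta\colon G_0(M)\lra G_0(M_\kk),\qquad\theta(\cG)=\big[\ker(w'|\cG)/u\cG\big]-\big[\ker(u|\cG)/w'\cG\big].$$
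Let $V\subset M$ be an integral closed subscheme. If $V\subset M_\kk$, then $\theta(\cO_V)=0$. If $V$ dominates $B_j$ with $j<r$, then $\theta(\cO_V)=[\cO_V/u]$, which is $\mu_j$ times the specialization of the generic fiber of~$V$. If $V$ dominates $B_r$, then $\theta(\cO_V)=-[\cO_V/w']$, which is $-\sum_j\mu_j$ times this specialization. Therefore,
\begin{equation}\label{first}
\chi=\sum_{j<r}\mu_j(\kappa_j-\kappa_r).
\end{equation}
Apply the same computation to a model of $\cM'$. There $w'$ acts by zero on the Koszul homology, so $\theta$ is the Gysin restriction to $u=0$. Taking leading terms, we find that the ordinary virtual class of $\cM'_r$ over $B_r$ is
\begin{equation}\label{virprime}
[\cM_r']^{\rm vir}=\sum_{j<r}\mu_j\nu_j'\in A_*(\cM'_\kk).
\end{equation}

\emph{Step 2: the degeneracy locus.}
Let $\cZ\subset\cM_r$ be the zero scheme of the cosection. By~\eqref{ucond},
\begin{equation}\label{small}
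p\in\fm\,w'R_r .
\end{equation}
By Section~\ref{normal}, $\cZ\otimes\F_p=(\cM_r'\otimes\F_p)\times_{\fM,F}\fM$. Since $w'$ vanishes on $\cM'$, it follows that $w'\in p\cO_\cZ\subset\fm w'\cO_\cZ$. The ideal $\fm$ is nilpotent on $\cZ$, so $w'$ and $p$ vanish on~$\cZ$. They also vanish on $\cM'_r$. Thus
$$\cZ=\cM_r'\times_{\fM,F}\fM.$$
Let $\phi\colon\cZ\to\cM_r'$ be the projection. It is flat, since $\fM$ is smooth.

Let $Z\subset M_r$ be the preimage of $\cZ$. Its ideal $I_Z$ in $U_r$ is generated by $s$ and $\si$. Let $Y$ be the normal cone of $Z$ in $U_r$ and
$$\cN=I_Z/(I_Z^2+\fm I_Z)$$
be the module of linear functions on $Y_\kk$. By~\eqref{small}, $p\in\fm I_Z$. Therefore $\cN$ can be computed from the embedding of $Z$ into $U_r\otimes\F_p$.

\emph{Step 3: a Lagrangian subbundle.}
Over $R_r/p$, composition with $F_C$ is a morphism of derived mapping stacks. Its tangent map $R\pi_*h^*T_\cX\to R\pi_*f^*T_\cX$ has cone $R\pi_*\cV$, where $\cV=h^*T_\cX\otimes\cB$. Its pullback to $\mathbf M$ is a derived scheme with truncation $Z$, quasi-smoothly embedded into $U_r\otimes\F_p$. Let $\Th$ be the restriction of its normal bundle to $Z_\kk$. We obtain
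\begin{itemize}
\item a map $e\colon\Th\to E|_{Z_\kk}$ which represents $R\pi_*\cV$, compatibly with the surjections $E\to H^1(f^*T_\cX)\to H^1(\cV)$;
\item an element $s'\in\Th\otimes\cN$ which embeds $Y_\kk$ into $\Th$ and satisfies $e(s')=\bar s$.
\end{itemize}
Here $\bar s$ and $\bar\si$ denote the linear parts of $s$ and $\si$ on $Y$ or on $Y_\kk$.

Let $J$ be the quotient of $\cN$ by the components of $\bar s$. It is the ideal of $Z$ in a square-zero extension $\overline Z\subset M_r\otimes\F_p$. Locally on the curve, extend $h$ to $\bar h$ over $\overline Z$. The differences $f-\bar h\circ F_C$ are local sections of $f^*T_\cX\otimes J$, well defined modulo $h^*T_\cX\otimes J$. They glue to an element $\xi\in H^0(\cV\otimes J)$. This is the obstruction to factoring $f$ through $F_C$ over $\overline Z$, so it is the image of $s'$ in $\ker(e\otimes J)$, up to a universal sign. Since $d(\bar h\circ F_C)=0$,
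$$df=(1\otimes d)\xi\qquad\hbox{over}~\overline Z.$$
Thus $\si|_{\overline Z}$ is the Serre pairing with $\xi$. Let $a$ be as in Lemma~\ref{mumford}, with its sign changed if necessary. Then $\bar\si-a(s')$ vanishes in $E^\vee\otimes J$. Since $Z_\kk$ is affine,
$$\bar\si=a(s')+A(\bar s)\qquad\hbox{for some}\quad A\colon E|_{Z_\kk}\lra E^\vee|_{Z_\kk}.$$

Deformation to the normal cone gives $\chi=\chi_{\bar s,\bar\si}(\cO_Y)$. Since $\fm$ is nilpotent on $Y$, we can view $[\cO_Y]$ as an element of $G_0(Y_\kk)$. On $Y_\kk$, both $\bar\si$ and $a(s')$ annihilate $\bar s$. So does $a(s')+zA(\bar s)$ for every $z\in\A^1$. The common zero locus of this section and $\bar s$ is $Z_\kk$, because $(e,a)$ is injective. By Section~\ref{kos}, we can therefore replace $\bar\si$ by $a(s')$.

The pair $(\bar s,a(s'))$ is the section $s'$ of the Lagrangian subbundle $\Th$. At each point, $\Th\cap E^\vee=\ker e=H^0(\cV)$. By Lemmas~\ref{spinor} and~\ref{parity}, the leading term of $\chi$ is
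\begin{equation}\label{second}
\epsilon\cdot0_\Th^![Y].
\end{equation}
It has the same dimension as the leading terms in~\eqref{first}, since $\Th$ and $E$ have the same rank.

\emph{Step 4: the cone.}
We claim that $0_\Th^![Y]$ is the pullback of $\phi^*[\cM_r']^{\rm vir}$ to $Z_\kk$. The cone $Y$ is a smooth pullback of the intrinsic normal cone of $\cZ$ over $\fM_{R_r}$. Flat base change along $F$ identifies the normal sheaf of $\cZ$ over $\fM_{R_r/p}$ with the pullback of that of $\cM_r'$. By~\eqref{small}, the closed fibers of these normal sheaves do not change if $R_r/p$ is replaced by $R_r$. It remains to check that this identification matches the fundamental cycles of the two intrinsic normal cones over $\fM_{R_r}$.

This can be checked on a smooth affine chart $P\to\fM_{R_r}$. By smoothness, the composition of $P\otimes\F_p\to\fM$ with $F$ lifts to a morphism $\widetilde F$ from the $p$-adic completion of $P$ to $\fM_{R_r}$. It is flat, because its reduction is. Since $p$ vanishes on $\cM_r'$, the pullback of $\cM'_r$ by $\widetilde F$ is $P\times_\fM\cZ$. Normal cones commute with flat base change. The resulting isomorphism of normal sheaves restricts on the closed fibers to the one above, which proves the claim.

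Combining the claim with \eqref{first}, \eqref{virprime}, \eqref{second}, and Lemma~\ref{model}(1), we obtain
\begin{equation}\label{chow}
\sum_{j<r}\mu_j\big(\nu_j-\nu_r-\epsilon\,\phi^*\nu_j'\big)=0\in A_*(\cM_\kk).
\end{equation}

\emph{Step 5: push-forward.}
Let $P\to\fM_{\F_p}$ be a smooth chart of relative dimension $c$. Its Frobenius morphism has degree $p^{\dim P}$ and factors through the finite flat morphism $P\to P\times_{\fM,F}\fM$ of degree~$p^c$. Thus $\phi$ has degree $p^{3g-3+N}$, which is also the degree of $F$ on $\Mb$. With $\varrho=\mathrm{st}\times\mathrm{ev}$, we have $(F\times{\rm id})\circ\varrho=\varrho\circ\phi$ on $\cZ_\kk$. Hence
$$(F\times{\rm id})_*\varrho_*\phi^*\nu_j'=p^{3g-3+N}\varrho_*\nu_j'=(F\times{\rm id})_*(F\times{\rm id})^*\varrho_*\nu_j'.$$
Since $(F\times{\rm id})_*$ is invertible on cohomology, \eqref{chow} implies~\eqref{enginee}.\qed

\section{Period functions}\label{period}

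We first choose the base $B$ so that~\eqref{ucond} holds. We then show that the elements $w_L$ of Section~\ref{brauer} are period functions. Section~\ref{perhilb} does this for Hilbert schemes at all primes, and Section~\ref{perhk} does it in general at large primes.

\subsection{The choice of the base}

Let $V$ be as in Section~\ref{brauer}, over $P=W[[t_1,\ldots,t_h]]$ with $h\ge2$, and let $H$ be an ample line bundle on $V$. We call $(V,H)$ \textsf{versal} if
\begin{itemize}
\item the Hodge spectral sequence degenerates and $\Fil^2H^2_\dR(V)$ has rank~1, with generator $\om$;
\item $H^2_\dR(V)$ has a perfect horizontal symmetric form $q$ such that $\Fil^1=\om^\perp$;
\item the derivatives $\nabla_i\om$ form a basis of $c_1(H)^\perp\subset\Fil^1/\Fil^2$ at every point.
\end{itemize}

\begin{lmm}\label{slice}
Suppose $(V,H)$ is versal and $a_2$ in~\eqref{pser} is not a unit. Let $L$ be a line bundle on $V_\kk$ which is linearly independent of $H$, both in $H^1(\Omega^1_{V_\kk})$ and in $\NS(V_\kk)_\Q$. For every $r\ge1$, there is a surjection $P\to R$ under which $w_L=t$ and the elements $w_j=[p^j](t)$, $j\le r$, factor as in~\eqref{ucond}.
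\end{lmm}

\begin{proof}
The linear term of $w_L$ is the cup product of the Kodaira-Spencer map with $c_1(L)$, which is nonzero. So we can take $t_1=w_L$. We claim that $[p^r](t_1)\notin pP$. Given this, a substitution $t_1=t$, $t_i=t^{e_i}$ with rapidly increasing exponents keeps this series nonzero modulo~$p$. The condition~\eqref{ucond} then follows from~\eqref{pser}.

If the claim fails, $L^{p^r}$ extends over $P/p$. The geometric generic fiber over $P/p$ then has Picard number at least~2. We rule this out as in \cite[Theorem~2.9]{Og}. Every class in its N\'eron-Severi group is represented by a line bundle $L'$ over a separable extension of the function field. The class $c_1(L')\in\Fil^1$ is horizontal. Differentiating $q(c_1(L'),\om)=0$ shows that
$$c_1(L')=y\,\om+z\,c_1(H)$$
for some functions $y,z$. Differentiating again gives $y\nabla_i\om+(\partial_iz)c_1(H)\in\Fil^2$ for all $i$. Since $h\ge2$, this forces $y=0$. The Cartier operator is $p^{-1}$-linear and takes de Rham Chern classes to Hodge Chern classes, so $z\in\F_p$. The map $\NS/p\to H^2_\dR$ is injective \cite[Section~1]{Og}. Thus the Picard number is~1.
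\end{proof}

Over the base $B$ provided by this lemma,
\begin{equation}\label{lifts}
\hbox{$L^i$ lifts to the geometric fiber over $x_j$ if and only if $p^j|i$.}
\end{equation}
Indeed, $t$ is a point of order exactly $p^j$ in the formal group over $R_j$.

\subsection{Hilbert schemes of surfaces}\label{perhilb}

Let $\cS\to B$ be a projective family of $K3$ or abelian surfaces, $\cX=\cS^{[n]}$, and $\cI$ be the universal ideal sheaf. The Kodaira-Spencer class $\mathrm{ks}\colon\cI\otimes T_\cX\to\cI[1]$ identifies $T_\cX$ with the traceless part of the relative ${\rm Ext}^1(\cI,\cI)$. Mukai's form is given by
$$\om(v_1,v_2)\,\eta=\tr\big(\mathrm{ks}(v_1)\circ\mathrm{ks}(v_2)\big).$$
It is nondegenerate by Serre duality. It is alternating, since it is skew-symmetric and $R$ has no 2-torsion.

\begin{prp}\label{per1}
After a universal change of the sign of $\om$, the element $w_L$ is a period function for every moduli space whose closed fiber has degree $(L,d)$.
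\end{prp}

\begin{proof}
We ignore universal signs. Let $T\subset\overline T$ and $f$ be as in~\eqref{per}. Let $\cF$ be the pullback of $\cI$ to $C\times_B\cS$ and $\pi$ be the projection to $\cS_T$. The line bundle $(\det R\pi_*\cF)^{-1}$ has class $L$ on $\cS_\kk$. Thus $w_L\in J$, and the obstruction to extending this line bundle is $w_L\eta$.

The obstruction to extending $\cF$ is $\mathrm{ks}(o(f))\in{\rm Ext}^2(\cF,\cF\otimes J)$, as is seen from local extensions of~$f$. Obstruction classes commute with $R\pi_*$, and the trace of the obstruction class of a perfect complex is the obstruction class of its determinant~\cite{LO}. It therefore suffices to show that
\begin{equation}\label{semireg}
\tr\,R\pi_*\mathrm{ks}(\xi)=\si(\xi)\,\eta\qquad\forall~\xi\in H^1(C;f^*T_\cX).
\end{equation}
By duality, each side is given by a section of $f^*\Omega^1_\cX\otimes\om_{C/T}$, compatibly with base change. It is enough to compare these sections at a point $c$ of the smooth locus, with values in an arbitrary $T$-scheme. Let $z$ be a coordinate at $c$ and $v\in f^*T_\cX|_c$. Let $\xi$ be the coboundary of the polar part $v/z$, so that $\si(\xi)=\om(v,df(\partial_z))$.

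The class $\mathrm{ks}(\xi)$ is the composition
$$\cF\lra\cF|_c\stackrel{\mathrm{ks}(v)}{\lra}\cF(c)|_c[1]\lra\cF[2].$$
By the cyclic property of the trace, the left-hand side of~\eqref{semireg} is the trace of the composition of $\mathrm{ks}(v)$ with
$$\cF(c)|_c\lra R\pi_*\cF[1]\lra\cF|_c[1].$$
The latter is the class of the extension $\cF(c)|_{2c}$, which is $\mathrm{ks}(df(\partial_z))$. This proves~\eqref{semireg}.
\end{proof}

\subsection{General symplectic families}\label{perhk}

In general there is no universal sheaf. We instead place the curve on an auxiliary surface and transfer the obstruction by the next lemma, which is a variant of Dwork's integrality lemma.

\begin{lmm}\label{dwork}
Let $p$ be odd and $V_1,V_2$ be as in Section~\ref{brauer}, with degenerate Hodge spectral sequences. Let $\rho\colon H^2_\dR(V_1)\to H^2_\dR(V_2)$ be a $P$-linear map which preserves $\Fil^1$ and commutes with the crystalline Frobenius at every point of $P$ with values in the Witt vectors of a perfect field. Then the induced map $\bar\rho\colon H^2(\cO_{V_1})\to H^2(\cO_{V_2})$ is the tangent map of a homomorphism $\Phi_{V_1}\to\Phi_{V_2}$.
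\end{lmm}

\begin{proof}
We need to show that the series $\exp_{V_2}\circ\bar\rho\circ\log_{V_1}$ over $P[1/p]$ has coefficients in $P$. Let $W'$ be the Witt ring of an algebraic closure of the fraction field of $P/p$, and choose $P\to W'$ lifting the inclusion. Integrality can be checked over $W'$. Since its residue field is infinite, it suffices to show that the series takes $\cN$-valued points to $\cN$-valued points for all $\cN=zW'[z]/(z^e)$.

Let $V$ be either variety, over $W'$. Denote by $\mathsf F$ the crystalline Frobenius, extended by $z\to z^p$, and let
$$\Xi_V=\big\{\xi\in H^2_\dR(V)\otimes\cN[1/p]:\ (1-\mathsf F/p)\xi\in H^2_\dR(V)\otimes\cN\big\}.$$
Since $\rho(\Xi_{V_1})\subset\Xi_{V_2}$, it is enough to prove that the image of $\Xi_V$ in $H^2(\cO_V)\otimes\cN[1/p]$ is $\log\Phi_V(\cN)$.

Embed $V$ into a projective space, with its standard lift of Frobenius. Let $\mathcal D$ be the completed divided power envelope and $\mathcal C$ be its \v Cech-de Rham complex. This complex is torsion-free, and $\mathsf F(\Fil^1\mathcal C)\subset p\,\mathcal C$. Let $\ga\in\Phi_V(\cN)$ be trivial modulo $z^m$. Lift a representing cocycle to a cochain $\tilde\ga\equiv1\pmod{z^m}$ with values in $1+\mathcal D\otimes\cN$. The total differential of $\log\tilde\ga$ has components $\log\check\delta\tilde\ga$ and $d\log\tilde\ga$, so it lies in $\Fil^1\mathcal C\otimes\cN$. By degeneration, its class in $H^3(\Fil^1\mathcal C)\otimes\cN$ is torsion, and hence zero. Write it as the differential of some $\zeta\in\Fil^1\mathcal C\otimes\cN$ divisible by $z^m$. Since
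$$(1-\mathsf F/p)\log\tilde\ga=p^{-1}\log(\tilde\ga^p/\mathsf F\tilde\ga)$$
is integral, the class $\xi_\ga=[\log\tilde\ga-\zeta]$ lies in $\Xi_V$. It lifts $\log\ga$ and is divisible by $z^m$.

Conversely, let $\xi\in\Xi_V$ have lowest term $yz^m$. Then $y$ is integral. After subtracting a suitable $\xi_\ga$, we can assume that $y\in\Fil^1$. In this case, $yz^m$ lies in $\Xi_V$ and has zero image, so it can be subtracted as well. The claim follows by descending induction on~$m$.
\end{proof}

Suppose now that $p$ is odd, that the Hodge cohomology of $\cX\to B$ is free, and that the Hodge spectral sequence degenerates. Assume
$$h^{1,0}=h^{0,1}=h^{0,3}=0,\qquad h^{2,0}=h^{0,2}=1.$$
Let $q$ be a perfect symmetric form on $H^2_\dR(\cX)$ such that $\Fil^1=\om^\perp$ and the crystalline Frobenius multiplies $q$ by $p^2$. Normalize $\om$ by $q(\om,\eta)=1$.

\begin{prp}\label{per2}
Let $L$ be a line bundle on $\cX_\kk$ and $c$ be an integer prime to $p$. Suppose that
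$$\int_Cf^*(\cdot)=c^{-1}q\big(c_1(L),\cdot\big)\qquad\forall~f\in\cM(\kk)$$
on the second crystalline cohomology. After a universal change of the sign of $\om$, the element $w=[c^{-1}](w_L)$ is a period function for $\cM$.
\end{prp}

\begin{proof}
Let $T\subset\overline T$ and $f$ be as in~\eqref{per}. Write $\cO_{\overline T}$ as a quotient of a power series ring $P$ over~$R$. The map $f$ and a projective embedding of $C$ give an embedding $\iota\colon C\to\cX_T\times\P^e$. Since $C_\kk$ is nodal, it lies on a smooth complete intersection surface $Y_\kk\subset\cX_\kk\times\P^e$, by~\cite{AK}. We take the successive degrees so large that $h^{1,0}(Y_\kk)=h^{0,1}(Y_\kk)=0$ and the equations lift first to the ideal of $C$ and then over $P$. We obtain a smooth surface $Y$ over $P$ such that $C$ is a relative Cartier divisor on $Y_T$. The odd Hodge groups of $Y_\kk$ vanish, so $Y$ satisfies the assumptions of Lemma~\ref{dwork}.

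Let $\rho\colon H^2_\dR(Y)\to H^2_\dR(\cX_P)$ be the adjoint of the pullback, with respect to the cup product and~$q$. It preserves $\Fil^1$ and commutes with Frobenius. By Lemma~\ref{dwork}, it induces a homomorphism $\tilde\rho\colon\Phi_Y\to\Phi_{\cX_P}$. We claim that
\begin{equation}\label{transfer}
\tilde\rho\big(w_{\cO(C_\kk)}\big)=w.
\end{equation}
It is enough to check this at the $W$-points of $P$, where the logarithm is injective. At such a point, $\log w_{L'}$ is the image of the crystalline class $c_1(L')$ in $H^2(\cO)$, for every line bundle $L'$. This is immediate from the cocycle defining $c_1(L')$; see \cite[Section~3]{BO}. By assumption, $\rho(c_1(\cO(C_\kk)))=c^{-1}c_1(L)$. This proves~\eqref{transfer}.

The bundle $\cO(C_\kk)$ extends over $T$, so $w\in J$ by~\eqref{transfer}. Over $\overline T$, the same identity gives $w=\int_Y\om\cup o(\cO(C))$. The obstruction $o(\cO(C))$ is the image of $o(\iota)$ under
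$$H^1(\iota^*T_Y\otimes J)\lra H^1(\cO_C(C)\otimes J)\lra H^2(\cO_Y)\otimes J.$$
By adjunction, $w=\pm\int_C\om(o(\iota),d\iota)$. Since $o(\iota)$ and $d\iota$ project to $o(f)$ and $df$, this is $\pm\si(o(f))$.
\end{proof}

\section{The formula for Hilbert schemes}\label{hilb}

Section~\ref{inv} identifies $F^*$ with $\Psi_p$, and Section~\ref{two} computes the sign in characteristic~2. The proof of Theorem~\ref{main1} is completed in Section~\ref{ind}.

\subsection{Invariance properties}\label{inv}

We use the following standard consequence of deformation invariance and of the Zariski density of monodromy; see \cite{Bu,O1} for $K3$ surfaces and \cite{BOPY,O1} for abelian surfaces. If $b$ and $b'$ are positive classes of the same divisibility and $\vph$ is admissible with $\vph(b)=b'$, then
\begin{equation}\label{invar}
\vph\,\GW^{S^{[n]}}_{(b,d)}=\GW^{S'^{[n]}}_{(b',d)}.
\end{equation}
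Indeed, the square and the divisibility determine the deformation type of $(S,b)$. So~\eqref{invar} holds for parallel transports, and these are Zariski dense among all such $\vph$.

By the same density, the action of an admissible $\vph$ on $H^*(S^{[n]})$ is a ring isomorphism that respects the Chern character of the universal subscheme. This property characterizes it, because the K\"unneth components of this Chern character generate the ring~\cite{LQW}. In particular, the specialization isomorphisms of Hilbert schemes are induced by those of the surfaces.

\begin{lmm}\label{galois}
Identify the $\ell$-adic cohomology groups of $\Mb$ over $\C$ and over $\kk$. Then $F^*$ acts on $\GW^{S^{[n]}}_{(b,d)}$ as $\Psi_p$.
\end{lmm}

\begin{proof}
Let $\tau\in{\rm Aut}(\C)$. Conjugation by $\tau$ induces isomorphisms on $\overline\Q_\ell$-cohomology. Rescale them in each degree, using a square root of the cyclotomic character, to ring isomorphisms $\tilde\tau$ that preserve cycle classes. Then $\tilde\tau\otimes\tilde\tau$ takes the GW-class of $(S,b,d)$ to that of $(S^\tau,b^\tau,d)$. By~\eqref{invar}, so does $1\otimes\tilde\tau$. Hence $\tilde\tau\otimes1$ fixes the GW-class, for either choice of the square root. Its K\"unneth components on $\Mb$ are therefore Galois-invariant elements of the groups $H^{2i}(\Mb;\Q_\ell(i))$. Since $\Mb$ is smooth and proper over $\Z$, the morphism $F$ multiplies such elements by~$p^i$.
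\end{proof}

\subsection{The sign in characteristic 2}\label{two}

For every $p$, we fix a surface $S_\kk$ of the required type such that $\NS(S_\kk)$ contains a hyperbolic plane. In the abelian case, we take the square of a supersingular elliptic curve. In the $K3$ case with $p$ odd, we take the Kummer surface of this square, which is elliptic with a section. In the $K3$ case with $p=2$, we take
\begin{equation}\label{mukai}
S_\kk=\Big\{\sum x_i^2y_i=\sum x_iy_i^2=0\Big\}\subset\P^2\times\P^2.
\end{equation}
Its N\'eron-Severi lattice is the sum of a hyperbolic plane and $D_{20}$; see~\cite{DK}.

\begin{prp}\label{sign}
Let $p=2$ and $X=S_\kk^{[n]}$. Frobenius vanishes on $H^2(\cO_{S_\kk})$, and $\om|_X$ is the polarization of a quadratic form. For every stable map $h\colon C'\to X$ of degree $(b,d)$,
$$h^0(h^*T_X\otimes\cB)\equiv d\pmod2.$$
\end{prp}

\begin{proof}
We first show that $\Omega^1_{S_\kk}=\Omega_1\oplus\Omega_2$, where each $\Omega_i$ is the square of a line bundle and is locally generated by an exact form. In the abelian case, this holds because the invariant form of a supersingular elliptic curve is locally exact. For~\eqref{mukai}, the differentials of the two equations are $\sum x_i^2dy_i$ and $\sum y_i^2dx_i$. Each spans a line subbundle of the cotangent bundle of one factor. The quotients are $\Omega_1=\cO(-2,2)$ and $\Omega_2=\cO(2,-2)$.

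Let $dx$ and $dy$ be local generators of $\Omega_1$ and $\Omega_2$. If $dx'=v\,dx$ is another one, then $\partial_xv=\partial_x^2x'=0$ and $\partial_yv=\partial_x\partial_yx'=0$, so $v$ is a square. Thus the transition functions of the forms $dx\wedge dy$ are the squares of those of a 2-torsion line bundle. This line bundle is trivial in both cases. Since $d(v^2x)=v^2dx$, we can rescale the functions $x$ so that the forms $dx\wedge dy$ glue to any given symplectic form on $S_\kk$. This form is locally exact, so it is killed by the Cartier operator. By duality, this gives the first claim.

The symmetric products $dx\,dy$ glue as well. On the locus of reduced subschemes in $X$, we obtain a quadratic form $Q=\sum_idx_i\,dy_i$. Its polarization is $\sum_idx_i\wedge dy_i$. This is $\om$, since Mukai's form on this locus is the sum of the forms of the factors; the equality specializes from characteristic~0.

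At a general point of the boundary divisor, $X$ is \'etale locally $(\A^2)^{[2]}\times(\A^2)^{n-2}$. The first factor has the chart formed by the ideals $(x^2+e_1x+e_2,\ y+z_0+z_1x)$. With $e_1=x_1+x_2$, $e_2=x_1x_2$, and $y_i=z_0+z_1x_i$,
$$dx_1\,dy_1+dx_2\,dy_2=dz_0\,de_1+dz_1\,(e_1de_1+de_2)+z_1\,(de_1)^2.$$
So $Q$ is regular in codimension~1, and hence everywhere.

Consider the natural map $\mathcal L_0=(\Omega_2^\vee)^{[n]}\to T_X$. In the chart, it takes the basis $\partial_y,x\partial_y$ to $\partial_{z_0},\partial_{z_1}$. Thus $\mathcal L_0$ is a Lagrangian subbundle outside of codimension~2. Since $\Omega_2$ is a square, $\det\mathcal L_0$ equals $\det\cO^{[n]}$ modulo squares.

The \'etale double cover of $X$ formed by the two families of Lagrangians is split by $\mathcal L_0$. Let $\mathrm{OG}\to X$ be the family whose general member is transverse to $\mathcal L_0$, with universal subbundle $\mathcal L$. Outside of codimension~2, the determinant of $\mathcal L\to\mathcal L_0^\vee$ is locally the square of a Pfaffian, up to a unit. Since $\mathrm{OG}$ is smooth, $\det\mathcal L\otimes\det\cO^{[n]}$ is a square on all of $\mathrm{OG}$. By Lemma~\ref{parity}, the map $h$ lifts to $\mathrm{OG}$ and $h^0(h^*T_X\otimes\cB)\equiv\deg\mathcal L\equiv d$.
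\end{proof}

\subsection{Proof of Theorem~\ref{main1}}\label{ind}

Fix a primitive positive class $b_1$ on $S$. For $u,v\in\Z^+$, choose a surface $S'$, a positive class $b'$ on $S'$ of divisibility $v$ and square $(uvb_1)^2$, and an admissible $\vph$ with $\vph(uvb_1)=b'$. By~\eqref{invar}, the class
$$\GW(u,v;d)=\vph^{-1}\GW^{S'^{[n]}}_{(b',d)}$$
is independent of these choices. We set it to zero if $d\notin\Z$. We claim that
\begin{equation}\label{rec}
\GW(u,p^rv;d)=\GW(p^ru,v;d)+(-1)^{d-d/p}\,\Psi_p\,\GW(u,p^{r-1}v;d/p)
\end{equation}
for all primes $p$, all $r\ge1$, and all $u,v$ with $p\nmid v$.

Let $\mathfrak e,\mathfrak f$ be the standard isotropic basis of the hyperbolic plane in $\NS(S_\kk)$. Choose an ample $H\equiv\mathfrak f\pmod p$. Let $L_1=\pm(\mathfrak e+i\mathfrak f)$, where $2i=(ub_1)^2$ and the sign is such that $L_1\cdot H>0$. Let $L=L_1^v$. The intersection matrix of $L$ and $H$ is invertible modulo $p$, so these classes are independent in $H^1(\Omega^1)$ and in $\NS_\Q$.

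The universal deformation space of $S_\kk$ is smooth over $W$, of relative dimension $20$ or $4$. Its divisor $w_H=0$ is smooth and carries a projective family, which is versal with respect to the cup product. By Section~\ref{brauer} and Proposition~\ref{sign}, the coefficient $a_2$ is not a unit. Lemma~\ref{slice} thus provides a family $\cS\to B$.

Let $\cM$ and $\cM'$ be the moduli spaces of maps to $\cS^{[n]}$ whose closed fibers have degrees $(L^{p^r},d)$ and $(L^{p^{r-1}},d/p)$. The second is empty if $p\nmid d$. Composition with $F_C$ multiplies degrees by $p$, and $\NS(S_\kk)$ is torsion-free. By Propositions~\ref{per1} and~\ref{sign}, Theorem~\ref{engine} applies with $\epsilon=(-1)^{d-d/p}$.

The specialization of N\'eron-Severi groups is injective. So the geometric fibers of $\cM$ and $\cM'$ over $x_j$ are the full moduli spaces for the lifted degrees. By~\eqref{lifts}, the lift of $L^{p^r}$ over $x_j$ has divisibility $p^{r-j}v$. The specialization isomorphisms of $\ell$-adic cohomology are admissible and match these lifts. By Lemma~\ref{galois}, the relation~\eqref{enginee} therefore becomes
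$$\sum_{j<r}\mu_j\Big(\GW(p^ju,p^{r-j}v;d)-\GW(p^ru,v;d)-\epsilon\,\Psi_p\GW(p^ju,p^{r-j-1}v;d/p)\Big)=0.$$
By induction on $r$, the terms with $j\ge1$ vanish. Since $\mu_0>0$, this proves~\eqref{rec}.

A divisor of $m=p^rv$ either divides $v$ or is $p$ times a divisor of $m/p$, but not both. By induction on $m$, the identity~\eqref{rec} thus gives
\begin{equation}\label{solved}
\GW(u,m;d)=\sum_{k|(m,d)}(-1)^{d-d/k}\,\Psi_k\,\GW(um/k,1;d/k).
\end{equation}
The $u=1$ case is~\eqref{main1e} for $b=mb_1$.\qed

\section{Arbitrary holomorphic symplectic varieties}\label{hk}

The proof of Theorem~\ref{main2} follows Section~\ref{ind}. In Section~\ref{orbits}, we replace~\eqref{invar} by an arithmetic statement and realize all relevant classes on a single variety. In Section~\ref{pf2}, we reduce this variety modulo large primes.

\subsection{Monodromy orbits}\label{orbits}

We use the following known facts.
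\begin{itemize}
\item By the global Torelli theorem~\cite{Ve} and deformation invariance, $\GW_\la$ is well defined for $\la\in\La^\vee-0$, and $\ga\,\GW_\la=\GW_{\ga\la}$ for every monodromy operator $\ga$; compare~\cite{O1}.
\item Some arithmetic subgroup of $G(\Q)$ acts on $H^*(X;\Q)$ through a subgroup of finite index in the monodromy group \cite{Ve,So}.
\item Every arithmetic subgroup of $G(\Q)$ contains a congruence subgroup. This holds for the spin group of any rational form of rank at least~5 and real Witt index at least~2; see~\cite{PR}.
\end{itemize}

Since $b_2\ge7$, we can deform $X$ to a projective variety such that $\NS(X)$ has signature $(1,4)$ and contains a multiple of $\be$. We can also assume that $\be\cdot H>0$ for an ample class $H$. Let $G_\NS\subset G$ be the spin group of $\NS(X)$. Choose an even $D_0$, divisible by the discriminants of $\La$ and $\NS(X)$, such that the principal congruence subgroup $\Gamma$ of level $D_0$ acts by monodromy. Write $\Gamma=G(\Q)\cap K$, where $K=\prod_lK_l$ is the corresponding compact open subgroup of the finite adelic points.

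For $u$ prime to $D_0$, we say that a primitive $\la\in\La^\vee$ has \textsf{type $u$} if $\la\in K_l\cdot u\be$ for all primes $l|D_0$.

\begin{lmm}\label{arith}
Let $u,v\in\Z^+$, with $u$ prime to $D_0$.
\begin{enumerate}
\item For every multiple $D$ of $D_0$ prime to $u$, there exists $\vph\in G_\NS(\Q)$ such that $\vph\equiv1$ modulo $D$ and $\vph(u\be)$ is primitive.
\item For every prime $p\nmid D_0$, there exists $\la\in\NS(X)_\Q$ of type $u$ such that $\la\cdot H>0$ and $\la$ is linearly independent of the primitive multiple of $H$ modulo $p$.
\item Let $\la$ have type $u$ and $\vph$ be a point of $G$ over a field of characteristic~$0$ with $\vph(u\be)=\la$. The class $\GW(u,v)=\vph^{-1}\GW_{v\la}$ is independent of $\la$ and $\vph$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) For $l|u$, the lattice $\NS(X)\otimes\Z_l$ is unimodular of rank~5. So it contains a primitive vector of square $q(u\be)$, and this vector lies in the $G_\NS(\Q_l)$-orbit of $u\be$. At all other primes, $u\be$ is primitive. The claim now follows from strong approximation for $G_\NS$.

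(2) Start with $\la=\vph(u\be)$. The group $\Gamma\cap G_\NS$ surjects onto $G_\NS(\F_p)$, so we can achieve the independence. If $q(\be)\ge0$, then $\la\cdot H>0$, because $G_\NS(\mathbb R)$ is connected. If $q(\be)<0$, then $\la$ defines a half-space in hyperbolic 4-space. Every orbit of the level $p$ subgroup of $\Gamma\cap G_\NS$ meets this half-space, since this subgroup is a lattice. So a translate of $\la$ by this subgroup is positive on~$H$.

(3) The stabilizer $G_\la$ is an indefinite spin group of a form of rank at least~5, extended by a vector group if $q(\la)=0$. It is connected and satisfies strong approximation, and $\Gamma\cap G_\la$ is Zariski dense in it. The density gives the independence of $\vph$. Two classes of type $u$ are conjugate under $G(\Q)$, by Witt's theorem and the surjectivity of the spinor norm on the orthogonal stabilizer. They are also conjugate under $K$, since $K_l$ is transitive on the primitive vectors of a given square for $l\nmid D_0$. By strong approximation for $G_\la$, they are conjugate under~$\Gamma$.
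\end{proof}

\subsection{Proof of Theorem~\ref{main2}}\label{pf2}

Take $H$ primitive. Choose a locally versal algebraic family of deformations of $(X,H)$ over a smooth connected base $\Delta$, of dimension $b_2-3$. After passing to a finite \'etale cover, we can assume that its monodromy on $H^*(X;\Q)$ lies in the image of $\Gamma$. Spread out this family, the point $X\in\Delta$, and the line bundles on $X$ over a smooth finitely generated $\Z[1/D]$-algebra $\mathcal A\subset\C$, where $D_0|D$. By the Fujiki relation, $q(y_1,y_2)$ is a fixed rational combination of
$$\int y_1y_2H^{\dim X-2}\qquad\hbox{and}\qquad\int y_1H^{\dim X-1}\int y_2H^{\dim X-1}.$$
So $q$ is defined in $\ell$-adic, de Rham, and crystalline cohomology, and Frobenius multiplies it by $p^2$.

After shrinking $\Spec\mathcal A$ and enlarging $D$, the following hold. The Hodge cohomology is locally free and the Hodge spectral sequence degenerates. The 2-form and $q$ are nondegenerate. The Kodaira-Spencer map is an isomorphism onto $c_1(H)^\perp$. Finally, $\mathcal A/p\ne0$ for all $p\nmid D$. None of these conditions involves $g$ or $N$. The first claim of the theorem is Lemma~\ref{arith}(1).

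Let $p\nmid D$, $r\ge1$, $u$ be prime to $D$, and $v$ be prime to $p$. Since $\mathcal A$ is smooth and $W$ has infinite transcendence degree, there is an injection $\mathcal A\to W$. Choose the identification of $\overline{W[1/p]}$ with $\C$ compatibly with it. Let $\la$ be as in Lemma~\ref{arith}(2), $c$ be the order of $\La^\vee/\La$, and $L$ be the reduction of the line bundle of class $cv\la$. Since $\NS(X)$ is unimodular at $p$, Lemma~\ref{slice} applies to the completion of the family at the reduction of $X$. It gives a family $\cX\to B$. We replace the coordinate $t$ by $[c^{-1}](w_L)$; this preserves~\eqref{ucond} for the elements $w_j=[p^j](t)$.

Let $\cM$ and $\cM'$ be the moduli spaces whose closed fibers have classes $p^rv\la$ and $p^{r-1}v\la$, in both $\ell$-adic and crystalline cohomology. These conditions select unions of connected components, since cycle classes respect algebraic equivalence. Cycle classes in both theories are also compatible with specialization from characteristic~0; see~\cite{BO} for the crystalline case. So the geometric fibers of $\cM$ and $\cM'$ over $x_j$ are the full moduli spaces for the lifted classes. By Proposition~\ref{per2}, Theorem~\ref{engine} applies with $\epsilon=1$.

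Let $X_j$ be the complex fiber over $x_j$ and $\be_j\in H^2(X_j;\Q)$ be the lift of $p^rv\la$. The scheme $B\otimes_W\C$ is connected and maps to $\Delta$. So the specialization isomorphisms between the $l$-adic cohomology groups of $X$ and $X_j$, for all $l\ne p$, are induced by a single \'etale path in $\Delta$. They are therefore the composition of a parallel transport with an element $(\ga_l)$ of $K$. Under this parallel transport,
$$\be_j=\ga_l(p^rv\la)\qquad\forall~l\ne p.$$
The group ${\rm Pic}(\cX_\kk)$ has no $p$-torsion, because $h^{1,0}=0$, and $L$ is not a $p$-th power in it. By~\eqref{lifts}, the $p$-adic divisibility of $\be_j$ is exactly $p^{r-j}$. Thus $\be_j$ is $p^{r-j}v$ times a primitive class of type $p^ju$. By Lemma~\ref{arith}(3), the relation~\eqref{enginee} becomes
$$\sum_{j<r}\mu_j\Big(\GW(p^ju,p^{r-j}v)-\GW(p^ru,v)-(F\times{\rm id})^*\GW(p^ju,p^{r-j-1}v)\Big)=0.$$
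A tautological class $\al\in H^{2a}(\Mb)$ is algebraic and defined over $\F_p$, so $F^*\al=p^a\al$. After pairing with $\al$, the operator $F^*$ thus becomes multiplication by $p^{3g-3+N-a}$. The two inductions that gave~\eqref{rec} and~\eqref{solved} now give
$$\int_{\Mb}\al\cdot\GW(1,m)=\sum_{k|m}k^{3g-3+N-a}\int_{\Mb}\al\cdot\GW(m/k,1)$$
for all $m$ prime to $D$. This is the second claim of the theorem.\qed

\end{document}
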